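\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bn}{\bar{n}}
\newcommand{\bmm}{\bar{m}}
\newcommand{\bp}{\bar{p}}
\newcommand{\bq}{\bar{q}}
\newcommand{\var}{\operatorname{var}}

\begin{document}

\title[Nonlinear embeddings, reflexivity and iterated duals.]{On nonlinear embeddings into reflexive spaces and into spaces with separable iterated duals.}
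\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Banach space which coarsely or uniformly embeds into a reflexive space is weakly sequentially complete. Hence, it is either reflexive or it contains $\ell_1$. We deduce that Kalton's Property $\cQ$ does not characterize embeddability into reflexive spaces. We also show that, for every $n\in\N$, there is a Banach space with separable $n$-th dual into which $c_0$ embeds both coarsely and uniformly.
\end{abstract}

\maketitle

\section{Introduction.}

Reflexivity is not determined by the uniform structure of a Banach space: M. Ribe constructed in \cite{Ri} a reflexive space $Y$ which is uniformly homeomorphic to $Y\oplus\ell_1$. On the other hand, N. Kalton showed in \cite{K} that $c_0$ embeds neither coarsely nor uniformly into a reflexive space. This paper is concerned with how far Kalton's theorem extends, both in the domain and in the target. We refer to \cite{BaL2} for an account of the area.

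For a map $f:(M,d)\to(N,\partial)$ between metric spaces and $t>0$, let
\begin{align*}
\omega_f(t)&=\sup\{\partial(f(x),f(y))\mid d(x,y)\leq t\},\\
\rho_f(t)&=\inf\{\partial(f(x),f(y))\mid d(x,y)\geq t\},\\
\overline{\rho}_f(t)&=\inf\{\partial(f(x),f(y))\mid d(x,y)=t\}.
\end{align*}
We call $f$ \emph{coarse} if $\omega_f$ is finite valued, and a \emph{coarse embedding} if, in addition, $\rho_f$ is unbounded. We call $f$ a \emph{uniform embedding} if it is uniformly continuous and $\rho_f$ never vanishes. Following \cite{Ro} and \cite{Br}, $f$ is \emph{solvent} if for every $n\in\N$ there is $R>0$ such that pairs at a distance in $[R,R+n]$ are sent to pairs at a distance greater than $n$. In this case $\overline{\rho}_f$ is unbounded. Every coarse embedding is solvent.

Kalton's obstruction is a concentration property for maps on interlacing graphs, called \emph{Property $\cQ$} (see Subsection \ref{subQ}). Reflexive spaces have it, and a nonreflexive space which has it admits an $\ell_1$-spreading model (see \cite{K}, Corollary 4.3 and Theorem 4.5). B. M. Braga proved that Property $\cQ$ passes from $Y$ to $X$ as soon as there is a coarse solvent map $X\to Y$, or a uniformly continuous map $f:B_X\to Y$ with $\overline{\rho}_f(t)>0$ for one $t\in(0,1)$ (see \cite{Br}, Theorem 4.1). So, if $Y$ is reflexive, such an $X$ is reflexive or has an $\ell_1$-spreading model.

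Many nonreflexive spaces have $\ell_1$-spreading models without containing $\ell_1$, and these results leave their status undecided. The main examples of nonreflexive spaces which do embed into reflexive spaces are the stable ones (see \cite{K}), and those are weakly sequentially complete (see \cite{GL}). This suggests the following problem, which goes back to \cite{K}.

\begin{problem}\label{P1}
Let $X$ be a separable Banach space.
\begin{enumerate}[(i)]
\item If $X$ coarsely embeds into a reflexive space, or $B_X$ uniformly embeds into one, must $X$ be weakly sequentially complete?
\item If $X$ has Property $\cQ$, must such embeddings exist?
\end{enumerate}
\end{problem}

Regarding the target, Kalton actually proved that if $c_0$ coarsely or uniformly embeds into $Y$, then some iterated dual $Y^{(n)}$ is nonseparable (see \cite{K}, Theorem 3.6). The number $n$ given by his proof depends on the embedding. The next problem is discussed in \cite{BrLPP}.

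\begin{problem}\label{P2}
Is there $n\in\N$ such that $Y^{(n)}$ is nonseparable whenever $c_0$ coarsely embeds into $Y$?
\end{problem}

For linear or Lipschitz embeddings, $n=2$ works. The closest result we know of is due to B. Sari, who recently showed that $c_0$ coarse Lipschitz embeds into a separable dual, and that the infimum of the possible distortions is $2$ (see \cite{S}). To the best of our knowledge, Problem \ref{P1} and Problem \ref{P2} have remained open. We solve both.

Let us describe our results. Section \ref{SecPre} contains the notation and some elementary constructions. In Section \ref{SecWSC}, we answer Problem \ref{P1}(i) positively, under the weak hypotheses of \cite{Br}.

\begin{theorem}\label{ThmWSC}
Let $X$ be a Banach space and $Y$ be a reflexive Banach space. Each of the following implies that $X$ is weakly sequentially complete.
\begin{enumerate}[(i)]
\item Some map $X\to Y$ is coarse and solvent.
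\item Some uniformly continuous $f:B_X\to Y$ satisfies $\overline{\rho}_f(t)>0$ for a $t\in(0,1)$.
\end{enumerate}
\end{theorem}

In particular, the copy of $\ell_1$ in Ribe's example cannot be avoided.

\begin{cor}\label{CorL1}
If a Banach space coarsely or uniformly embeds into a reflexive space, then it is either reflexive or it contains an isomorphic copy of $\ell_1$.
\end{cor}

Our starting point is the idea behind Theorem 4.1 of \cite{Br}. If all the separated pairs of a configuration are at almost the same distance, then a dilation moves that distance to any prescribed value, and so a lower bound for $f$ at a single distance suffices. In \cite{K} and \cite{Br} the configurations are indexed by $k$-tuples of integers. We apply the idea to weighted tuples of unbounded length, which we build from an arbitrary weakly Cauchy sequence.

Tuples of a fixed length are not enough. Indeed, in Section \ref{SecQ} we answer Problem \ref{P1}(ii) negatively.

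\begin{theorem}\label{ThmQ}
There is a separable Banach space $Z$ with Property $\cQ$ which is not weakly sequentially complete. Hence, $Z$ does not coarsely embed, and $B_Z$ does not uniformly embed, into any reflexive space.
\end{theorem}

In Section \ref{SecDual}, which is independent of Sections \ref{SecWSC} and \ref{SecQ}, we answer Problem \ref{P2} negatively.

\begin{theorem}\label{ThmDual}
Let $n\in\N$ and $\alpha\in(0,1)$. There are a Banach space $Y$ with $Y^{(n)}$ separable, a constant $L$ and a map $F:c_0\to Y$ such that
$$\|x-y\|\leq\|F(x)-F(y)\|\leq L\max\{\|x-y\|,\|x-y\|^\alpha\},\ \ \text{ for all }\ x,y\in c_0.$$
\end{theorem}

Such an $F$ is a uniform embedding, and it is bi-Lipschitz for large distances. Every separable metric space Lipschitz embeds into $c_0$ (see \cite{A}), so $Y$ is coarsely and uniformly universal for separable metric spaces.

\section{Preliminaries.}\label{SecPre}

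We work with real Banach spaces, $B_X$ is the closed unit ball of $X$, and $\N=\{1,2,\ldots\}$. A space is \emph{weakly sequentially complete} if all its weakly Cauchy sequences converge weakly. We will use Rosenthal's theorem: a bounded sequence has a subsequence which is either weakly Cauchy or equivalent to the $\ell_1$-basis (see \cite{Ros}).

A \emph{tuple} is a finite, possibly empty, strictly increasing sequence $\bn=(n_1,\ldots,n_k)$ in $\N$. We write $\bn|i=(n_1,\ldots,n_i)$, and we attach to $\bn$ the intervals of integers
$$I_i(\bn)=[n_i,n_{i+1}],\ \text{ for }\ i<k,\ \ \text{ and }\ \ I_k(\bn)=[n_k,\infty).$$

\subsection{Property $\cQ$.}\label{subQ}
For $\M\subset\N$, let $[\M]^k$ be the set of tuples of length $k$ in $\M$. Join distinct $\bn,\bmm\in[\N]^k$ by an edge if $n_1\leq m_1\leq\ldots\leq n_k\leq m_k$, or vice versa. The resulting graph has diameter $k$. A Banach space $X$ has \emph{Property $\cQ$} if there is $C>0$ such that, for every $k$ and every $1$-Lipschitz $f:[\N]^k\to X$, there is an infinite $\M\subset\N$ with $\|f(\bn)-f(\bmm)\|\leq C$ whenever $\bn,\bmm\in[\M]^k$ and $n_k<m_1$.

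\subsection{Averaging rules.}\label{subRules}
The next definition is modeled on the repeated averages of \cite{AMT}. What matters for us is that the weight of a term is decided before the later terms are known.

\begin{defi}
Let $w$ be a function from the nonempty tuples to $(0,1]$. The \emph{mass} of $\bn=(n_1,\ldots,n_k)$ is $|\bn|_w=\sum_{i\leq k}w(\bn|i)$. We call $w$ a \emph{rule} if every infinite increasing sequence in $\N$ has an initial segment of mass exactly $1$. In this case, we let
$$\cT_w=\{\bn\mid |\bn|_w\leq 1\}\ \ \text{ and }\ \ \cC_w=\{\bn\mid |\bn|_w=1\}.$$
\end{defi}

The tree $\cT_w$ has no infinite branch. If $|\bn|_w<1$, then every extension $(\bn,n)$ by one term belongs to $\cT_w$. So, $\cC_w$ is the set of maximal nodes of $\cT_w$. For the constant rule $w\equiv1/k$, we have $\cC_w=[\N]^k$.

\begin{defi}
Let $\bn=(n_1,\ldots,n_k)$ and $\bmm=(m_1,\ldots,m_l)$ be in $\cC_w$. Let $a_i$ and $b_j$ be the masses of $\bn|i$ and $\bmm|j$, so $a_0=b_0=0$. We say that $\bn$ and $\bmm$ are \emph{$w$-interlaced} if, for all $1\leq i\leq k$ and $1\leq j\leq l$,
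$$a_{i-1}<b_{j-1}\ \Rightarrow\ n_i<m_j\ \ \text{ and }\ \ b_{j-1}<a_{i-1}\ \Rightarrow\ m_j<n_i.$$
\end{defi}

Rules can be composed. Let $v$ and $w_1,w_2,\ldots$ be rules. An infinite increasing sequence splits in a unique way into consecutive tuples $\bq_1,\bq_2,\ldots$ such that $\bq_j\in\cC_{w_{p_j}}$, where $p_j$ is the first term of $\bq_j$. Give the $i$-th term of $\bq_j$ the weight
$$v(p_1,\ldots,p_j)\cdot w_{p_j}(\bq_j|i).$$
This number depends only on that term and on the preceding ones, and the weights in $\bq_j$ add up to $v(p_1,\ldots,p_j)$. Hence, we have defined a rule $w$, the \emph{composition of $v$ with $(w_p)_p$}. The elements of $\cC_w$ are the concatenations $(\bq_1,\ldots,\bq_k)$ as above for which $\bp=(p_1,\ldots,p_k)\in\cC_v$.

\subsection{Limits along a rule.}\label{subLim}
Fix a nonprincipal ultrafilter $\cU$ on $\N$, and let $w$ be a rule. As $\cT_w$ has no infinite branch, we can define ultrafilters $\cV_{\bn}$ on $\cC_w$, for $\bn\in\cT_w$, by recursion. If $\bn\in\cC_w$, then $\cV_{\bn}$ is the principal ultrafilter at $\bn$. Otherwise,
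$$A\in\cV_{\bn}\ \ \Leftrightarrow\ \ \{n\mid A\in\cV_{(\bn,n)}\}\in\cU.$$
We write $\cV=\cV_\emptyset$. By induction on the tree, the set of elements of $\cC_w$ extending $\bn$ belongs to $\cV_{\bn}$. In particular, the first term of a tuple tends to infinity along $\cV$.

If $g$ maps $\cC_w$ into a compact Hausdorff space, we let $\hat g(\bn)=\lim_{\cV_{\bn}}g$, for $\bn\in\cT_w$. Then $\hat g$ extends $g$, and
\begin{equation}\label{EqLim}
\hat g(\bn)=\lim_{n,\cU}\hat g(\bn,n),\ \ \text{ for all }\ \bn\in\cT_w\setminus\cC_w.
\end{equation}

\section{Weak sequential completeness.}\label{SecWSC}

The proof of Theorem \ref{ThmWSC} has two ingredients. The first is a concentration property of reflexive spaces which holds for every rule. For constant rules it is due to Kalton (see \cite{K}, Section 4).

\begin{lemma}\label{LemConc}
Let $Y$ be reflexive, $w$ be a rule and $g:\cC_w\to Y$ be bounded. Assume that $\|g(\bn)-g(\bmm)\|\leq C$ whenever $\bn$ and $\bmm$ are $w$-interlaced. Then there is $y\in Y$ such that $\lim_{\bn,\cV}\|g(\bn)-y\|\leq C$.
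\end{lemma}

\begin{proof}
As $Y$ is reflexive, we can define $\hat g:\cT_w\to Y$ using the weak topology. Let $y=\hat g(\emptyset)$. For $\bn\in\cC_w$, let $r(\bn)=\|g(\bn)-y\|$, and pick $\varphi(\bn)\in B_{Y^*}$ with $\langle\varphi(\bn),g(\bn)-y\rangle=r(\bn)$. Define $\hat\varphi$ using the weak$^*$ topology. We must show that $\hat r(\emptyset)\leq C$.

Fix $\eta>0$. Starting from $\bn=\bmm=\emptyset$, we enlarge $\bn,\bmm\in\cT_w$ one term at a time, while preserving the inequalities
\begin{equation}\label{EqInv}
\langle\hat\varphi(\bn),\hat g(\bmm)-y\rangle<\eta\ \ \text{ and }\ \ \hat r(\bn)>\hat r(\emptyset)-\eta.
\end{equation}
They hold at the start. As long as one of the tuples has mass less than $1$, we add a term to the tuple of smaller mass (to $\bn$, in case of a tie). By (\ref{EqLim}), the set of terms whose addition preserves (\ref{EqInv}) belongs to $\cU$. We choose one which is larger than all the terms chosen so far. Since $\cT_w$ has no infinite branch, the process stops, and at that point $\bn,\bmm\in\cC_w$.

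The smaller of the two masses never decreases during the process. It equals the mass of $\bn|(i-1)$ when $n_i$ is chosen, and the mass of $\bmm|(j-1)$ when $m_j$ is chosen. Hence, $\bn$ and $\bmm$ are $w$-interlaced, and
$$C\geq\langle\varphi(\bn),g(\bn)-y\rangle-\langle\varphi(\bn),g(\bmm)-y\rangle>r(\bn)-\eta>\hat r(\emptyset)-2\eta.$$
Letting $\eta\to0$ finishes the proof.
\end{proof}

The second ingredient is the main step. It says that every weakly Cauchy sequence admits a rule whose interlaced averages are close in norm.

\begin{prop}\label{PropRule}
Let $(x_n)_n$ be a weakly Cauchy sequence in $B_X$, and let $\eps>0$. There is a rule $w$ such that the convex combinations
$$u(\bn)=\sum_iw(\bn|i)x_{n_i},\ \ \bn\in\cC_w,$$
satisfy $\|u(\bn)-u(\bmm)\|\leq5\eps$ whenever $\bn$ and $\bmm$ are $w$-interlaced.
\end{prop}

\begin{proof}
Let $K$ be $B_{X^*}$ with the weak$^*$ topology. Call a set $I\subset\N$ \emph{bad} for $x^*\in K$ if $|x^*(x_m-x_n)|\geq\eps$ for some $m,n\in I$. For a rule $w$ and $\bn\in\cC_w$, let
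$$\Lambda_w(\bn,x^*)=\sum_{i:\ I_i(\bn)\text{ is bad for }x^*}w(\bn|i)\ \in[0,1].$$
Call $A\subset K$ \emph{small} if, for every $\delta>0$, there is a rule $w$ such that $\Lambda_w\leq\delta$ on $\cC_w\times A$. The empty set is small, and subsets of small sets are small. We will show that $K$ is small.

Suppose that $w$ is the composition of $v$ with $(w_p)_p$, and write $\bn\in\cC_w$ as $(\bq_1,\ldots,\bq_k)$, as in Subsection \ref{subRules}. The interval of $\bn$ which starts at the $i$-th term of $\bq_j$ is contained both in $I_i(\bq_j)$ and in $I_j(\bp)$. A set containing a bad set is bad, so
\begin{equation}\label{EqComp}
\Lambda_w(\bn,x^*)\leq\sum_{j:\ I_j(\bp)\text{ is bad for }x^*}v(\bp|j)\,\Lambda_{w_{p_j}}(\bq_j,x^*).
\end{equation}

\medskip
\textbf{Claim 1:} A finite union of small sets is small.
\medskip

Let $A$ and $A'$ be small, let $\delta>0$, and let $v$ and $v'$ be the corresponding rules. Let $w$ be the composition of $v$ with the constant family $w_p=v'$. If $x^*\in A$, the right hand side of (\ref{EqComp}) is at most $\Lambda_v(\bp,x^*)\leq\delta$. If $x^*\in A'$, it is at most $\max_j\Lambda_{v'}(\bq_j,x^*)\leq\delta$. This proves Claim 1.

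\medskip
\textbf{Claim 2:} $K$ is small.
\medskip

Let $H$ be the set of points of $K$ which have no small neighborhood. Then $H$ is closed and, by Claim 1, every compact subset of $K\setminus H$ is small. So, it is enough to show that $H=\emptyset$. Suppose otherwise. As $(x_n)_n$ is weakly Cauchy, $H$ is the union of the closed sets
$$H_N=\{x^*\in H\mid |x^*(x_m-x_n)|\leq\eps/2,\text{ for all }m,n\geq N\}.$$
By the Baire category theorem, there are $N\in\N$, $x_0^*\in H$ and a closed neighborhood $V$ of $x_0^*$ in $K$ such that $V\cap H\subset H_N$. For $p\in\N$, let
$$V_p=\{x^*\in V\mid [N,p]\text{ is bad for }x^*\}.$$
These sets are compact, they increase with $p$, and they do not meet $H$. Hence, they are small. Given $\delta>0$, pick rules $w_p$ with $\Lambda_{w_p}\leq\delta$ on $\cC_{w_p}\times V_p$. Pick an integer $k\geq(N+1)/\delta$, and let $w$ be the composition of $v\equiv1/k$ with $(w_p)_p$.

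Fix $x^*\in V$ and $\bn\in\cC_w$. The indices $j$ with $x^*\in V_{p_j}$ contribute at most $\delta$ to the sum in (\ref{EqComp}). Consider any other index $j$ in that sum, and assume that $N\leq j<k$. As $p_j\geq j\geq N$ and $[p_j,p_{j+1}]$ is bad for $x^*$, we have $x^*\in V_{p_{j+1}}\setminus V_{p_j}$. This happens for at most one $j$. Counting also the indices $j<N$ and $j=k$, we get
$$\Lambda_w(\bn,x^*)\leq\delta+\frac{N+1}{k}\leq2\delta.$$
So, $V$ is small, which contradicts $x_0^*\in H$. This proves Claim 2.

\medskip
By Claim 2, there is a rule $w$ with $\Lambda_w\leq\eps$ on $\cC_w\times K$. Let $\bn$ and $\bmm$ be $w$-interlaced, and let $a_i$ and $b_j$ be the masses of their initial segments. For $\xi\in[0,1)$, let $i=i(\xi)$ and $j=j(\xi)$ be determined by $\xi\in[a_{i-1},a_i)\cap[b_{j-1},b_j)$. Then
$$u(\bn)-u(\bmm)=\int_0^1\big(x_{n_{i(\xi)}}-x_{m_{j(\xi)}}\big)\,d\xi.$$

If $n_i\leq m_j$, then both $n_i$ and $m_j$ belong to $I_i(\bn)$. This is clear if $n_i$ is the last term of $\bn$, and otherwise $b_{j-1}<a_i$ gives $m_j<n_{i+1}$. Similarly, if $m_j\leq n_i$, then both belong to $I_j(\bmm)$. Therefore, given $x^*\in K$, we have $|x^*(x_{n_i}-x_{m_j})|<\eps$ unless $I_i(\bn)$ or $I_j(\bmm)$ is bad for $x^*$. The set of those exceptional $\xi$ has measure at most $\Lambda_w(\bn,x^*)+\Lambda_w(\bmm,x^*)\leq2\eps$, and the integrand has norm at most $2$. We conclude that $|x^*(u(\bn)-u(\bmm))|\leq5\eps$, for all $x^*\in K$.
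\end{proof}

We now combine the two ingredients by the dilation argument of \cite{Br}, Theorem 4.1, with the ultrafilter $\cV$ in the place of Ramsey's theorem.

\begin{theorem}\label{ThmIneq}
Assume that $X$ is not weakly sequentially complete and that $Y$ is reflexive. Then every bounded map $f:B_X\to Y$ satisfies
$$\overline{\rho}_f(t)\leq3\,\omega_f(s),\ \ \text{ for all }\ t\in(0,1)\ \text{ and all }\ s>0.$$
\end{theorem}

\begin{proof}
As $\omega_f$ is nondecreasing, we may assume that $s<t$ and $t+2s\leq1$. Pick a sequence $(x_n)_n$ in $B_X$ which converges weak$^*$ to some $x^{**}\in X^{**}\setminus X$, and let $c>0$ be the distance from $x^{**}$ to $X$. Let $w$ and $u$ be given by Proposition \ref{PropRule} for $\eps=cs/10$.

Since $u(\bmm)\in\operatorname{conv}\{x_n\mid n\geq m_1\}$, we have that $u(\bmm)$ converges weak$^*$ to $x^{**}$ along $\cV$. Hence, for all $\bn\in\cC_w$,
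$$a(\bn):=\lim_{\bmm,\cV}\|u(\bn)-u(\bmm)\|\geq\|u(\bn)-x^{**}\|\geq c.$$
Let $\lambda=t/\lim_{\cV}a$, so $0<\lambda\leq1/c$. The set $A=\{\bn\mid|\lambda a(\bn)-t|<s\}$ belongs to $\cV$, and, for each $\bn\in A$, so does
$$A(\bn)=\big\{\bmm\ \big|\ \big|\lambda\|u(\bn)-u(\bmm)\|-t\big|<s\big\}.$$

Fix $\bp\in A$, and let $z(\bn)=\lambda(u(\bn)-u(\bp))$. Let $R:X\to B_X$ be the radial retraction, which is $2$-Lipschitz, and set $g=f\circ R\circ z$. If $\bn$ and $\bmm$ are $w$-interlaced, then
$$\|R(z(\bn))-R(z(\bmm))\|\leq10\lambda\eps\leq s.$$
So, by Lemma \ref{LemConc}, there is $y\in Y$ such that, given $\eta>0$, the set
$$D=\{\bn\mid\|g(\bn)-y\|<\omega_f(s)+\eta\}$$
belongs to $\cV$.

Pick $\bn\in A\cap A(\bp)\cap D$, and then $\bmm\in A(\bn)\cap A(\bp)\cap D$. The points $x=z(\bn)$ and $x'=z(\bmm)$ have norm less than $t+s$. So, they are fixed by $R$, and $\|f(x)-f(x')\|\leq2\omega_f(s)+2\eta$. Also, $\|x-x'\|\in(t-s,t+s)$. The point $x''=x+t(x'-x)/\|x'-x\|$ is within $s$ of $x'$, hence it lies in $B_X$. As $\|x-x''\|=t$, we obtain
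$$\overline{\rho}_f(t)\leq\|f(x)-f(x'')\|\leq3\omega_f(s)+2\eta.$$
Since $\eta$ is arbitrary, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmWSC}]
Suppose that $X$ is not weakly sequentially complete. Let $f:X\to Y$ be coarse and $t>0$. Applying Theorem \ref{ThmIneq} to $x\in B_X\mapsto f(2tx)$, with the distances $1/2$ and $1/(2t)$, we get $\overline{\rho}_f(t)\leq3\omega_f(1)$. So, $f$ is not solvent. If $f:B_X\to Y$ is uniformly continuous, then it is bounded. Letting $s\to0$ in Theorem \ref{ThmIneq}, we see that $\overline{\rho}_f$ vanishes on $(0,1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorL1}]
If the space does not contain $\ell_1$, then each of its bounded sequences has a weakly Cauchy subsequence. By Theorem \ref{ThmWSC}, this subsequence converges weakly. So, the space is reflexive.
\end{proof}

\begin{remark}
In Theorem \ref{ThmWSC}, it is not enough to assume that $Y$ is weakly sequentially complete. Indeed, $c_0$ embeds coarsely and uniformly into a space with the Schur property (see \cite{K2}).
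\end{remark}

\section{Property $\cQ$ is not sufficient.}\label{SecQ}

Let $T$ be Tsirelson's space, in the form given by Figiel and Johnson, and let $(t_n)_n$ be its unit vector basis. We need the following standard facts (see \cite{CS}, Chapter I).
\begin{enumerate}[(a)]
\item $(t_n)_n$ is normalized and $1$-unconditional, and $T$ does not contain $\ell_1$.
\item If $y_1,\ldots,y_k$ are successive blocks supported after $k$, then $\|\sum_ly_l\|\geq\frac12\sum_l\|y_l\|$.
\item If $(p_j)_j$ and $(q_j)_j$ are strictly increasing and $p_j\leq q_j$ for all $j$, then $\|\sum_jb_jt_{p_j}\|\leq\|\sum_jb_jt_{q_j}\|$, for all $(b_j)_j\in c_{00}$.
\end{enumerate}

Our example is the James space over $T$, a construction which comes from \cite{BeHO}. For $x\in c_{00}$ and an interval $I\subset\N$, let $\sigma_I(x)=\sum_{n\in I}x_n$. Let $Z$ be the completion of $c_{00}$ under
$$\|x\|=\sup\Big\{\Big\|\sum_{j=1}^r\sigma_{I_j}(x)\,t_{\min I_j}\Big\|_T\ \Big|\ I_1<\ldots<I_r\text{ are finite intervals}\Big\},$$
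and let $(e_n)_n$ be the unit vectors, which have norm $1$.

By (a) and (c), if $x$ is supported in an interval $I$, then only subintervals of $I$ are needed to compute $\|x\|$. It follows that $(e_n)_n$ is a bimonotone basis of $Z$, and that (b) also holds in $Z$. By (b), this basis is boundedly complete. So, the closed balls of $Z$ are compact for the topology of coordinatewise convergence.

\begin{proof}[Proof of Theorem \ref{ThmQ}]
We first show that $Z$ is not weakly sequentially complete. Let $(n_i)_i$ be strictly increasing, and consider a finite sum $x=\sum_ib_i(e_{n_{2i}}-e_{n_{2i-1}})$. For an interval $I$, the number $\sigma_I(x)$ is a sum of at most two terms. A term $b_i$ appears if $I$ contains $n_{2i}$ but not $n_{2i-1}$, and a term $-b_i$ appears if $I$ contains $n_{2i-1}$ but not $n_{2i}$. In both cases, $\min I\leq n_{2i}$. Along successive intervals, the indices $i$ of the terms of each kind strictly increase. Hence, (a) and (c) give
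$$\|x\|\leq2\Big\|\sum_ib_it_{n_{2i}}\Big\|_T.$$
As $T$ does not contain $\ell_1$, no subsequence of $(e_n)_n$ is equivalent to the $\ell_1$-basis. So, $(e_n)_n$ has a weakly Cauchy subsequence. Its only possible weak limit is $0$, but $\sigma_\N$ is a bounded functional and $\sigma_\N(e_n)=1$ for all $n$.

Property $\cQ$ follows from a gliding hump argument (see \cite{BrLPP} for related arguments in dual spaces). Let $f:[\N]^k\to Z$ be $1$-Lipschitz, hence bounded. We use Subsection \ref{subLim} with $w\equiv1/k$ and the coordinatewise topology. Let $r(\bn)=\|f(\bn)-\hat f(\emptyset)\|$, and let
$$d(n_1,\ldots,n_i)=\hat f(n_1,\ldots,n_i)-\hat f(n_1,\ldots,n_{i-1}).$$
By (\ref{EqLim}), this vector tends to $0$ coordinatewise as $n_i$ runs along $\cU$. So, given $\eta>0$, we can choose $n_1<m_1<\ldots<n_k<m_k$, in this order, so that $\hat r(\bn|i)>\hat r(\emptyset)-\eta$ for all $i\leq k$, and so that the vectors
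$$d(\bn|1),\ -d(\bmm|1),\ \ldots,\ d(\bn|k),\ -d(\bmm|k)$$
are within $\eta/k$ of successive blocks supported after $2k$. Their sum is $f(\bn)-f(\bmm)$. By (b),
$$1\geq\|f(\bn)-f(\bmm)\|\geq\frac12\Big(\sum_{i\leq k}\|d(\bn|i)\|-\eta\Big)-2\eta\geq\frac{r(\bn)-\eta}{2}-2\eta\geq\frac{\hat r(\emptyset)}{2}-3\eta.$$
Therefore, $\hat r(\emptyset)\leq2$. Using (\ref{EqLim}) again, we can choose the elements of an infinite set $\M$ one by one so that $\hat r<3$ on all tuples in $\M$ of length at most $k$. Then $f([\M]^k)$ has diameter at most $6$, and $Z$ has Property $\cQ$.

The last statement of the theorem now follows from Theorem \ref{ThmWSC}.
\end{proof}

\section{Embeddings into spaces with separable iterated duals.}\label{SecDual}

To prove Theorem \ref{ThmDual}, we show that an embedding of $c_0$ into a space $E$ yields an embedding into a space which has two more separable duals than $E$. The new target is built from spaces of the type introduced by James \cite{J} and Lindenstrauss \cite{Li}, in the form given by Bellenot \cite{Be}.

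For $p\in[1,\infty)$ and a sequence $z=(z_n)_n$ in $E$, let
$$\var_p(z)=\sup_{n_1<\ldots<n_r}\Big(\sum_{i<r}\|z_{n_{i+1}}-z_{n_i}\|^p\Big)^{1/p}.$$
Let $(E_n)_n$ be an increasing sequence of finite dimensional subspaces of $E$ with dense union, and let $p>1$. We denote by $J_p((E_n)_n)$ the Banach space of all null sequences $z\in\prod_nE_n$ with $\var_p(z)<\infty$, normed by $\var_p$. Notice that $\sup_n\|z_n\|\leq\var_p(z)$ on this space. The next lemma is known (see \cite{Be} for $p=2$). We include a proof since we need large values of $p$.

\begin{lemma}\label{LemJ}
Let $J=J_p((E_n)_n)$. Then $J^{**}/J$ is isomorphic to $E$. If $E^{(m)}$ is separable, then so is $J^{(m+2)}$.
\end{lemma}

\begin{proof}
Let $P_nz=(z_1,\ldots,z_n,0,\ldots)$. For $z\in J$, we have $\var_p(P_nz)\leq\var_p(z)$ and
$$\var_p(z-P_nz)^p\leq\sup_{i>n}\|z_i\|^p+\var_p((z_i)_{i>n})^p.$$
The last term tends to $0$, because $\var_p^p$ is superadditive over disjoint intervals. So, the coordinates form a monotone finite dimensional decomposition of $J$. If $y_1,\ldots,y_r$ are successive blocks, each increment of their sum involves at most two of them. Hence,
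$$\var_p\Big(\sum_ly_l\Big)^p\leq2^{p-1}\sum_l\var_p(y_l)^p.$$
As $p>1$, the decomposition is shrinking. Therefore, $J^*$ is separable, and $J^{**}$ is canonically identified with the space of all $z\in\prod_nE_n$ such that $\sup_n\var_p(P_nz)<\infty$, i.e., such that $\var_p(z)<\infty$ (see \cite{LT}, Proposition 1.b.2 and Section 1.g).

Such sequences are Cauchy, and $z\mapsto\lim_nz_n$ is a bounded operator $J^{**}\to E$ with kernel $J$. It is onto, since every vector of $E$ is the limit of some $z\in\prod_nE_n$ with $\var_1(z)<\infty$. Taking duals $i$ times, we see that $J^{(i+2)}$ is separable whenever $J^{(i)}$ and $E^{(i)}$ are. If $E^{(m)}$ is separable, then so is $E^{(i)}$ for all $i\leq m$, and the last statement follows by induction.
\end{proof}

The main point of this section is that vectors of $c_0$ can be encoded, in a bi-Lipschitz way, by paths of finite length which end at the origin and are finite dimensional at each time. We identify $\ell_\infty^n$ with the span of the first $n$ unit vectors of $c_0$.

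\begin{lemma}\label{LemPath}
There are maps $\gamma_n:c_0\to\ell_\infty^{n+1}$, $n\in\N$, such that, for all $x,y\in c_0$,
\begin{enumerate}[(i)]
\item $\|\gamma_n(x)\|\leq2\sup_{i\geq n}|x_i|$,
\item $\sum_n\|\gamma_{n+1}(x)-\gamma_n(x)\|\leq3\|x\|$, and
\item $\frac1{16}\|x-y\|\leq\sup_n\|\gamma_n(x)-\gamma_n(y)\|\leq4\|x-y\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0\leq a\leq b$ and $\xi\in\R$, let
$$\phi_{a,b}(\xi)=\operatorname{sign}(\xi)\big((|\xi|-a)_+-(|\xi|-b)_+\big).$$
This function is odd and nondecreasing, it vanishes on $[-a,a]$, it has slope $1$ on $[a,b]$, and its absolute value is at most $b-a$. Moreover, $\phi_{a,b}(\xi)$ is $1$-Lipschitz in each of the variables $a$, $b$ and $\xi$. Let $\tau_n(x)=\sup_{i\geq n}|x_i|$, and define
$$\gamma_n(x)=\big(\tau_n(x),\phi_{a,b}(x_1),\phi_{a,b}(x_2),\ldots\big),\ \ \text{ where }\ a=\tau_{n+1}(x)\ \text{ and }\ b=2\tau_n(x).$$
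As $|x_i|\leq a$ for $i>n$, we have $\gamma_n(x)\in\ell_\infty^{n+1}$. Item (i) is clear. Item (ii) follows from
$$\|\gamma_{n+1}(x)-\gamma_n(x)\|\leq\big(\tau_{n+1}(x)-\tau_{n+2}(x)\big)+2\big(\tau_n(x)-\tau_{n+1}(x)\big).$$
The upper estimate in (iii) holds because each $\tau_n$ is $1$-Lipschitz.

For the lower estimate, let $d=\|x-y\|>0$ and $D=\sup_n\|\gamma_n(x)-\gamma_n(y)\|$. Looking at the first coordinate, we have $|\tau_n(x)-\tau_n(y)|\leq D$ for all $n$. Pick $i$ with $|x_i-y_i|=d$. After exchanging $x$ and $y$, or changing the sign of both, we may assume that $x_i\geq|y_i|$. So, $y_i=x_i-d$ and $x_i\geq d/2$.

Let $n$ be the largest integer with $\tau_n(x)\geq x_i/2$, and let $a=\tau_{n+1}(x)$ and $b=2\tau_n(x)$. Then $[x_i/2,x_i]\subset[a,b]$, so
$$\phi_{a,b}(x_i)-\phi_{a,b}(y_i)\geq\min\{d,x_i/2\}\geq d/4.$$
Replacing $a$ and $b$ by $\tau_{n+1}(y)$ and $2\tau_n(y)$ changes $\phi_{a,b}(y_i)$ by at most $3D$. Hence, $D\geq d/4-3D$.
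\end{proof}

For $\alpha\in(0,1]$, call $F:c_0\to E$ an \emph{$\alpha$-embedding} if $F(0)=0$, if $F$ satisfies the inequalities in Theorem \ref{ThmDual} for some $L\geq1$, and if $F$ maps each bounded subset of each $\ell_\infty^n$ into a finite dimensional subspace of $E$.

In the next proof, each ball of $c_0$ is treated with its own exponent $p$, and the resulting maps are glued along annuli. This device goes back to \cite{Ri} (see also \cite{BaL}).

\begin{prop}\label{PropStep}
Let $0<\beta<\alpha\leq1$. If $c_0$ has an $\alpha$-embedding into a space $E$ with $E^{(m)}$ separable, then it has a $\beta$-embedding into a space $Y$ with $Y^{(m+2)}$ separable.
\end{prop}

\begin{proof}
Let $F:c_0\to E$ be an $\alpha$-embedding with constant $L$. Fix an integer $j\geq0$, and let $R=2^{j+2}$. Choose increasing finite dimensional subspaces $E^j_n$ of $E$, with dense union, such that $F(2RB_{\ell_\infty^{n+1}})\subset E^j_n$. For $x\in RB_{c_0}$, let
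$$G_j(x)=\big(F(\gamma_n(x))\big)_n.$$
By Lemma \ref{LemPath}(i), this is a null sequence in $\prod_nE^j_n$.

The map $F$ is $\alpha$-H\"older on $2RB_{c_0}$, say with constant $H$. So, Lemma \ref{LemPath}(ii) gives $\var_{1/\alpha}(G_j(x))\leq H(3R)^\alpha$. Let $x,y\in RB_{c_0}$, $d=\|x-y\|$ and $z=G_j(x)-G_j(y)$. Then
$$\var_{1/\alpha}(z)\leq V_j:=2H(3R)^\alpha,$$
and, by Lemma \ref{LemPath}(iii), every increment of $z$ has norm at most $8L\max\{d,d^\alpha\}$. Hence, for $p>1/\alpha$ and $\theta=1/(\alpha p)$,
$$\var_p(z)\leq\big(8L\max\{d,d^\alpha\}\big)^{1-\theta}\,V_j^\theta.$$
Choose $p=p_j$ so large that $V_j^\theta\leq2$ and $\alpha(1-\theta)\geq\beta$, and let $Y_j=J_{p_j}((E^j_n)_n)$. As $G_j(0)=0$, the map $G_j$ takes values in $Y_j$. Using $\var_p(z)\geq\sup_n\|z_n\|$ and Lemma \ref{LemPath}(iii) for the lower estimate, we get
\begin{equation}\label{EqBall}
\frac{d}{16}\leq\|G_j(x)-G_j(y)\|_{Y_j}\leq16L\max\{d,d^\beta\}.
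\end{equation}
The constants in (\ref{EqBall}) do not depend on $j$. Let $Y=(\oplus_{j\geq0}Y_j)_{\ell_2}$. By Lemma \ref{LemJ}, $Y^{(m+2)}=(\oplus_jY_j^{(m+2)})_{\ell_2}$ is separable.

For $j\geq1$, let $\psi_j:[0,\infty)\to[0,1]$ be equal to $1$ on $[2^{j-1},2^{j+1}]$, equal to $0$ outside $(2^{j-2},2^{j+2})$, and affine on the two remaining intervals. Let $\psi_0$ be equal to $1$ on $[0,2]$, equal to $0$ on $[4,\infty)$, and affine in between. As $t|\psi_j'(t)|\leq2$, the maps $\pi_j(x)=\psi_j(\|x\|)x$ are $3$-Lipschitz. Also, $\pi_j$ takes values in $2^{j+2}B_{c_0}$, and each $x$ has $\pi_j(x)\neq0$ for at most four indices $j$.

Given $x,y\in c_0$, there is $j$ such that $\|\pi_j(x)-\pi_j(y)\|\geq\|x-y\|/3$. Indeed, say $\|y\|\leq\|x\|$, and let $j\geq0$ be minimal with $\|x\|\leq2^{j+1}$. Then $\pi_j(x)=x$. If $j=0$ or $\|y\|\geq\|x\|/2$, then $\pi_j(y)=y$ as well. Otherwise,
$$\|\pi_j(x)-\pi_j(y)\|\geq\|x\|-\|y\|\geq\|x-y\|/3.$$

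Define $G:c_0\to Y$ by $G(x)=(G_j(\pi_j(x)))_{j\geq0}$. By (\ref{EqBall}), for all $x,y\in c_0$ and $d=\|x-y\|$,
$$\frac{d}{48}\leq\|G(x)-G(y)\|\leq48\sqrt8\,L\max\{d,d^\beta\}.$$
Finally, let $x$ range over a bounded subset of $\ell_\infty^n$. Then only finitely many $j$ are involved and, by Lemma \ref{LemPath}(i), the sequence $G_j(\pi_j(x))$ vanishes after its $n$-th term. So, $G(x)$ stays in a finite dimensional subspace of $Y$. Therefore, $48G$ is a $\beta$-embedding.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmDual}]
The identity of $c_0$ is a $1$-embedding, and $c_0^*$ is separable. Apply Proposition \ref{PropStep} $n$ times, along exponents $1=\alpha_0>\alpha_1>\ldots>\alpha_n=\alpha$. We obtain an $\alpha$-embedding of $c_0$ into a space $Y$ such that $Y^{(2n+1)}$, and hence $Y^{(n)}$, is separable.
\end{proof}

\begin{remark}
For $n\geq2$, Theorem \ref{ThmDual} fails with $\alpha=1$. Indeed, a space with separable bidual has the Radon-Nikod\'ym property, so differentiating a Lipschitz embedding would produce a linear copy of $c_0$ in it.
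\end{remark}

\section{Open questions.}

The conclusion of Lemma \ref{LemConc} is a strengthening of Property $\cQ$. We do not know whether it accounts for all the obstructions to embeddability into reflexive spaces.

\begin{problem}
Let $X$ be a separable Banach space. Assume that there is $C>0$ such that, for every rule $w$ and every bounded $g:\cC_w\to X$ which sends $w$-interlaced pairs to pairs at distance at most $1$, some set in $\cV$ has image of diameter at most $C$. Does $X$ coarsely embed into a reflexive space?
\end{problem}

Theorem \ref{ThmDual} shows that separability of $X^{(n)}$, for $n\geq2$, is not inherited under coarse embeddings, even by spaces without copies of $\ell_1$. Quasi-reflexivity may behave differently.

\begin{problem}
Assume that $X$ does not contain $\ell_1$ and coarsely embeds into a quasi-reflexive space. Is $X$ quasi-reflexive?
\end{problem}

Our proof of Theorem \ref{ThmDual} gives a constant $L$ which is exponential in $n$.

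\begin{problem}
What is the order of growth, as $n\to\infty$, of the least distortion of a coarse Lipschitz embedding of $c_0$ into a space with separable $n$-th dual?
\end{problem}

\end{document}
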